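\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\ep}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\title{Global stability for the inviscid rotating Boussinesq equations around the stratified rest state: 2D3C and axisymmetric flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
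We prove global stability of the linearly stratified rest state for the inviscid Boussinesq equations rotating about the vertical axis, both for two-dimensional three-component (2D3C) flows and for axisymmetric flows on $\R^3$. Let $f$ be the Coriolis parameter and $\beta$ the Brunt--V\"ais\"al\"a frequency. If $\frac12<\beta/f<2$ and $\beta\neq f$, then every smooth localized perturbation of small size $\ep$ with uniform potential vorticity exists for all time, decays like $t^{-1/2}$, and scatters. The best previous lifespan for 2D3C flows was $\ep^{-2}$. In the 2D3C class the interval $(\frac12,2)$ is optimal for our estimates, up to its endpoints: outside $[\frac12,2]$ the Sobolev norm can be amplified by $e^{cK}$ at time $K^2\ep^{-2}$. For 3D flows without symmetry, in the same range as the global result, we obtain the lifespan $\ep^{-M}$ for any $M$, provided the data are regular enough.
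\end{abstract}

\section{Introduction}
An inviscid stratified fluid in a frame rotating about the vertical direction $e_3$ is described by the Boussinesq equations
\begin{equation*}
\left\{\begin{aligned}
&\p_t u+u\cdot\nabla u+fe_3\times u+\nabla\tilde p=\tilde b\,e_3,\\
&\p_t\tilde b+u\cdot\nabla\tilde b=0,\qquad \nabla\cdot u=0.
\end{aligned}\right.
\end{equation*}
Here $u$, $\tilde b$, $\tilde p$ are the velocity, buoyancy and pressure, and $f>0$ is the Coriolis parameter. The stratified rest state with Brunt--V\"ais\"al\"a frequency $\beta>0$ is $u=0$, $\tilde b=\beta^2x_3$. Writing $\tilde b=\beta^2x_3+\beta\theta$, we find that $U=(u,\theta)$ solves
\begin{equation}\label{eq-main}
\left\{\begin{aligned}
&\p_t u+u\cdot\nabla u+fe_3\times u+\nabla p=\beta\theta e_3,\\
&\p_t\theta+u\cdot\nabla\theta+\beta u_3=0,\\
&\nabla\cdot u=0,\qquad U|_{t=0}=U_{in}.
\end{aligned}\right.
\end{equation}
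By Ertel's theorem, the potential vorticity $(\curl u+fe_3)\cdot\nabla(\beta x_3+\theta)$ is transported by $u$. Hence $\nabla U$ can tend to zero uniformly only if this quantity is identically $f\beta$, that is,
\begin{equation}\label{eq-pv}
\beta(\p_1u_2-\p_2u_1)+f\p_3\theta+\curl u\cdot\nabla\theta=0.
\end{equation}
We call a datum \emph{admissible} if it is divergence free and satisfies \eqref{eq-pv}. We call it \emph{symmetric} if it lies in one of two classes preserved by \eqref{eq-main}:
\begin{itemize}
\item \emph{2D3C flows} ($d=2$): all four components depend only on $x=(x_1,x_3)\in\R^2$;
\item \emph{axisymmetric flows} ($d=3$): $u(Rx)=Ru(x)$ and $\theta(Rx)=\theta(x)$ for all rotations $R$ of $\R^3$ about $e_3$. Swirl is allowed.
\end{itemize}
The question we address is the following.

\medskip
\textbf{Global stability}: For which $f,\beta$ do small, smooth, localized admissible data give global solutions that return to rest?
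\medskip

Without dissipation, decay has to come from the dispersion of inertia-gravity waves, whose frequency is
\begin{equation}\label{def-om}
\omega(\xi)=|\xi|^{-1}\big(\beta^2(\xi_1^2+\xi_2^2)+f^2\xi_3^2\big)^{1/2}.
\end{equation}
For rotation alone the linear decay rate on $\R^3$ is $t^{-1}$. Guo, Huang, Pausader and Widmayer \cite{GHPW23} obtained arbitrary polynomial lifespans for axisymmetric data. Guo, Pausader and Widmayer \cite{GPW23} then proved global existence, and Ren and Tian \cite{RT24} removed the symmetry. The $\beta$-plane equation has the same decay rate and is also globally stable \cite{PW18}.

Stratification lowers the rate to $t^{-1/2}$. For the 2D system without rotation, Elgindi and Widmayer \cite{EW15} reached the time $\ep^{-4/3}$ for data of size $\ep$, and Jurja and Ko \cite{JK25} did so without localization. Jurja and Widmayer \cite{JW24} reached $\ep^{-2}$. This is the limit of the usual energy inequality, and they singled out the later behavior as an open problem.

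When both effects are present, most work concerns the limit of large $f$ and $\beta$; see \cite{EM96,BMN99,JKL22}. The closest result to ours is due to Del Zotto, Melzi and Xiang \cite{DMX26}. For admissible 2D3C data they obtained the lifespan $\ep^{-4/3}$ when $\beta\ne f$, and $\ep^{-2}$ when
\begin{equation}\label{eq-nr}
\tfrac12<\beta/f<2,\qquad \beta\neq f.
\end{equation}
In this range there are no three-wave resonances \cite{SW02}. We know of no published global stability result for \eqref{eq-main}.

We show that under \eqref{eq-nr} the lifespan is infinite. Let $S=x\cdot\nabla$, let $\Gamma^\alpha=\p^{\alpha'}(S-1)^{\alpha_0}$ for $\alpha=(\alpha',\alpha_0)$, and set
\begin{equation*}
\|U\|_{\mathcal D}=\sum_{|\alpha|\le s}\|\Gamma^\alpha U\|_{L^1\cap L^2(\R^d)},\qquad n=\lfloor s/2\rfloor+10.
\end{equation*}
The integer $s\ge10^4$ is fixed, and we have not tried to lower it. The constants $\ep_0,c,C>0$ below depend only on $f,\beta,s$.

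\begin{theorem}\label{thm-global}
Assume \eqref{eq-nr}. If $U_{in}$ is admissible and symmetric and $\|U_{in}\|_{\mathcal D}\le\ep\le\ep_0$, then \eqref{eq-main} has a unique solution $U\in C([0,\infty);H^s)$. For all $t\ge0$,
\begin{subequations}
\begin{align}
\|U(t)\|_{H^s}&\le C\ep\jp t^{C\ep^2},\label{main-e}\\
\|U(t)\|_{W^{n,\infty}}&\le C\ep\jp t^{-1/2},\label{main-d}\\
\|U(t)-U_\infty(t)\|_{H^n}&\le C\ep^2\jp t^{-1/10},\label{main-s}
\end{align}
\end{subequations}
where $U_\infty$ is a solution of the linearized system with $\|U_\infty(t)\|_{H^n}\le C\ep$.
\end{theorem}

The next theorem covers the other ratios and shows that they behave differently.

\begin{theorem}\label{thm-res}
{\rm(i)} Let $\beta\ne f$. If $U_{in}$ is admissible and symmetric and $\|U_{in}\|_{\mathcal D}\le\ep\le\ep_0$, then the solution exists for $t\le c\,\ep^{-2}|\ln\ep|^2$. On this interval it satisfies \eqref{main-d} and $\|U(t)\|_{H^s}\le C\ep\, e^{C\ep\sqrt t}$.

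{\rm(ii)} Let $\beta/f\notin[\frac12,2]$. For every $K\ge1$ and every $\ep$ small enough depending on $K$, there is an admissible 2D3C datum with $\|U_{in}\|_{\mathcal D}\le\ep$ whose solution satisfies
\begin{equation*}
\|U(K^2\ep^{-2})\|_{H^s}\ge c\,\ep\, e^{cK}.
\end{equation*}
In particular, \eqref{main-e} fails.
\end{theorem}

Without symmetry we prove a long, but finite, lifespan.

\begin{theorem}\label{thm-3d}
Assume \eqref{eq-nr} and $d=3$. If $U_{in}$ is admissible and $\|U_{in}\|_{\mathcal D}\le\ep\le\ep_0$, then the solution exists for $t\le\ep^{-s/600}$. On this interval it satisfies \eqref{main-d} and $\|U(t)\|_{H^s}\le C\ep$.
\end{theorem}

\begin{remark}
Any divergence-free $u_{in}$ with zero vertical vorticity, together with $\theta_{in}=0$, is admissible. For 2D3C flows, \eqref{eq-pv} says that the map $(x_1+u_2/f,\,x_3+\theta/\beta)$ preserves area, and it does not restrict $(u_1,u_3)$. Our norm is finite on Schwartz functions, but it is much stronger than the norms in \cite{DMX26}.
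\end{remark}

\begin{remark}
The rate in \eqref{main-d} is sharp. The computation in Section \ref{sec-back} also applies under \eqref{eq-nr}, with $-\pi/4$ replaced by $\pi/4$ if $\beta<f$. It gives global solutions for which $\int_0^t\|\nabla U\|_{L^\infty}$ grows like $\ep\sqrt t$.
\end{remark}

\begin{remark}
Theorem \ref{thm-res}{\rm(ii)} asserts norm growth, not blow-up. We leave open global existence for $\beta/f\in\{\frac12,1,2\}$, the optimal range for axisymmetric flows, and global existence without symmetry. For the last question, our argument is stopped by the final term of \eqref{eq-q}.
\end{remark}

\noindent\textbf{Main idea of proof:} We start from a device of Chen and Zhang \cite{CZ26}, who studied the stability threshold of viscous stratified Couette flow. Their zero mode is a 2D internal wave. Its vertical velocity decays too slowly for the energy estimate, so they rewrite it as a time derivative of the temperature and integrate by parts in time. The horizontal velocity and the vertical derivatives are ``good components'' with better dispersion, as Li, Sun, Wang, Wei and Zhang \cite{LSWZ25} had observed for rotating flows. Both parts of this scheme have counterparts for \eqref{eq-main}.

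For the energy, there is no viscosity to absorb the derivative lost by integrating by parts in time. We therefore use the material derivative, and we apply it to the product of all three factors in the energy identity. Under \eqref{eq-nr} this product oscillates. We obtain a modified energy $\mathcal E$ with, schematically,
\begin{equation*}
\frac{d}{dt}\mathcal E\lesssim\|U\|_{W^{n,\infty}}^2\,\mathcal E\lesssim\frac{\ep^2}{t}\,\mathcal E .
\end{equation*}
This is an instance of the modified energy method of \cite{HITW15}.

For the decay, a normal form \cite{S85} makes the equation cubic, as in \cite{DMX26}, where the inverse phase is also written as a superposition of products. The direct $L^1$ bound for the cubic terms is $t^{-1/2}$, which again stops at time $\ep^{-2}$. The good components supply the missing gain. The horizontal velocity of a wave is a vertical derivative, so its transport term is a sum of brackets $\p_iF\,\p_3G-\p_3F\,\p_iG$. In the manner of Klainerman's null forms \cite{K86}, these gain a factor $|x|^{-1}$ from the scaling field $S$, which was used for related systems in \cite{GHPW23,GPW23,JW24}. The waves decay almost like $t^{-1/3}$ in $L^{3-}$, so the cubic terms are bounded in $L^1$ by
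\begin{equation*}
\|\jp x^{-1}\|_{L^{3+}}\|U\|_{L^{3-}}^2\|U\|_{L^\infty}\lesssim\ep^3t^{-\frac76+}.
\end{equation*}

Theorem \ref{thm-res}(ii) comes from parametric subharmonic instability \cite{MB77}: a slowly decaying wave amplifies short waves of half its frequency. We prove it by the short-wave method of \cite{FV91,LH91}.

\section{Preliminary}
\subsection{Notation}
We write $\jp y=(1+|y|^2)^{1/2}$ and $D_t=\p_t+u\cdot\nabla$. Constants in $\lesssim$ depend only on $f,\beta,s$. When $d=2$ we set $x_2=\xi_2=0$ and $\p_2=0$. The exponents
\begin{equation*}
\delta=\frac{100}{s}\le\frac1{100},\qquad \kappa=\frac13-\delta,\qquad r=\frac2{1-\kappa}\in(2,3),\qquad r'=\frac r{r-1}
\end{equation*}
are chosen so that
\begin{equation}\label{eq-exp}
\kappa+\frac2r=1,\qquad \kappa+\frac1r=\frac1{r'},\qquad \jp x^{-1}\in L^{1/\kappa}(\R^d).
\end{equation}

Fix an even $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Put $\varphi(y)=\chi(y)-\chi(2y)$ and $P_k=\varphi(2^{-k}|D|)$ for $k\in\mathbb Z$. We use
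\begin{equation*}
|F|_j=\sum_{|\alpha|\le j}|\Gamma^\alpha F|,\quad
\|F\|_{j,p}=\sum_{|\alpha|\le j}\|\Gamma^\alpha F\|_{L^p},\quad
\|F\|_{j,*}=\sum_{|\alpha|\le j}\sum_{k\in\mathbb Z}\|P_k\Gamma^\alpha F\|_{L^\infty},
\end{equation*}
and write $F_\alpha=\Gamma^\alpha F$ for a multi-index $\alpha$. Since $[\p_i,S]=\p_i$, reordering the vector fields gives equivalent norms. Bernstein's inequality yields
\begin{equation}\label{eq-bern}
\|F\|_{j,\infty}\le\|F\|_{j,*}\lesssim\|F\|_{j+2,p}\quad(2\le p<\infty),\qquad
\|\nabla F\|_{j,*}\lesssim\|F\|_{j+2,\infty}.
\end{equation}

\subsection{The Fourier multipliers}
Let $\M$ be the class of matrix Fourier multipliers whose symbols are smooth on $\R^d\setminus\{0\}$ and homogeneous of degree zero. The letter $m$ denotes an element of $\M$ that may change from line to line. These operators commute with $\Gamma^\alpha$. They are bounded for $\|\cdot\|_{j,p}$ when $1<p<\infty$. They satisfy $\|mP_kF\|_{L^p}\lesssim\|P_kF\|_{L^p}$ for $1\le p\le\infty$, so they are also bounded for $\|\cdot\|_{j,*}$. All these bounds, and the next one, depend on finitely many derivatives of the symbol on the unit sphere.

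\begin{lemma}\label{lem-com}
For $m\in\M$ we have $\|[u\cdot\nabla,m]G\|_{L^2}\lesssim\|\nabla u\|_{0,*}\|G\|_{L^2}$.
\end{lemma}
\begin{proof}
It suffices to bound $[P_lu\cdot\nabla,m]$ on $L^2$ by $2^l\|P_lu\|_{L^\infty}$. On $\sum_{k\le l+5}P_kG$, each half of the commutator obeys this bound. On $P_kG$ with $k>l+5$, we may localize $m$ to $|\xi|\approx2^k$. The first absolute moment of its kernel is then $O(2^{-k})$, so the output has norm $\lesssim\|\nabla P_lu\|_{L^\infty}\|P_kG\|_{L^2}$. These outputs have frequency $\approx2^k$ and are almost orthogonal.
\end{proof}

The symbol $\omega$ takes values between $f$ and $\beta$. Under \eqref{eq-nr}, every number $\pm\omega(\xi)\pm\omega(\xi')\pm\omega(\xi'')$ therefore lies in the compact set
\begin{equation*}
\Sigma=\big\{y:\ 2\min(f,\beta)-\max(f,\beta)\le|y|\le3\max(f,\beta)\big\}\subset\R\setminus\{0\}.
\end{equation*}
In that case we fix a real Schwartz function $h$ with $\int h(\tau)e^{iy\tau}d\tau=(iy)^{-1}$ on $\Sigma$. If $I(\tau)$ is the Fourier transform of a finite measure supported in $\Sigma$, then
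\begin{equation}\label{eq-h}
I(0)=\int_\R h(\tau)\,\p_\tau I(\tau)\,d\tau.
\end{equation}

\subsection{Reformulation of the system}
Let $\PP$ act as the Leray projection on $u$ and as the identity on $\theta$. Set
\begin{equation*}
AU=(-fu_2,\,fu_1,\,-\beta\theta,\,\beta u_3),\qquad \A=\PP A\PP,\qquad \N(U,U')=u\cdot\nabla U'.
\end{equation*}
Then \eqref{eq-main} reads $\p_tU+\A U=-\PP\N(U,U)$.

The symbol of $\A$ is real and skew. On the three-dimensional range of $\PP(\xi)$ its eigenvalues are $0$ and $\pm i\omega(\xi)$, and its kernel is spanned by
\begin{equation*}
\mathbf g(\xi)=(-\beta\xi_2,\,\beta\xi_1,\,0,\,f\xi_3),\qquad|\mathbf g|=\omega|\xi|.
\end{equation*}
Let $\Pi_0=\mathbf g\otimes\mathbf g/|\mathbf g|^2$, $\Pi=\PP-\Pi_0$ and $\Pi_\pm=\frac12(\Pi\mp i\A/\omega)$. These operators belong to $\M$, and
\begin{equation}\label{eq-group}
e^{\tau\A}\Pi=e^{i\tau\omega}\Pi_++e^{-i\tau\omega}\Pi_-.
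\end{equation}
The operator $e^{\tau\A}$ belongs to $\M$ with bounds $O(\jp\tau^C)$. All these operators preserve axisymmetry.

We split $U$ into its wave part $W=\Pi U$ and its vortical part $V=\Pi_0U$, with velocities $w$ and $v$. With $L=\p_t+\A$,
\begin{equation}\label{eq-w}
LW=-\Pi\N(U,U)=-\Pi\big(\N(W,W)+\mathcal R\big),\qquad \mathcal R=w\cdot\nabla V+v\cdot\nabla U.
\end{equation}
The linear part of \eqref{eq-pv} has Fourier transform $i\mathbf g\cdot\hat U$. The quadratic part is
\begin{equation*}
q=\curl u\cdot\nabla\theta=\dv(\theta\curl u)=\dv(u\times\nabla\theta).
\end{equation*}
So for admissible solutions $V$ is quadratic:
\begin{equation}\label{eq-v}
V=|D|^{-1}m\,q,\qquad \nabla V=m\,q,\qquad V=m(\theta\curl u).
\end{equation}

Next we identify the good components. On $\{\xi_3=0\}$, a vector in the range of $\Pi(\xi)$ has horizontal velocity orthogonal to both $(\xi_1,\xi_2)$ and $(-\xi_2,\xi_1)$. Thus the first two rows of $\Pi(\xi)$ vanish there, and they are smoothly divisible by $\xi_3/|\xi|$. Together with $\dv w=0$, this gives
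\begin{equation*}
w_1=\p_3a_1,\quad w_2=\p_3a_2,\quad w_3=-\p_1a_1-\p_2a_2,\qquad a=(a_1,a_2)=m|D|^{-1}W.
\end{equation*}
The field $a$ is axisymmetric if $U$ is. In terms of $Q_i(F,G)=\p_iF\,\p_3G-\p_3F\,\p_iG$, we have
\begin{align}
\N(W,W)&=-Q_1(a_1,W)-Q_2(a_2,W),\label{eq-nww}\\
q&=Q_1(u_2,\theta)-Q_2(u_1,\theta)+(\p_1\theta\,\p_2u_3-\p_2\theta\,\p_1u_3).\label{eq-q}
\end{align}

Let $\Omega=x_1\p_2-x_2\p_1$, which is zero when $d=2$. On an axisymmetric field $F$, the componentwise derivative $\Omega F$ is a constant matrix times $F$. Also $[\Omega,S]=0$, and $[\Omega,\p_i]$ is a constant-coefficient derivative. Hence symmetric fields satisfy
\begin{equation}\label{eq-rot}
|\Omega F_\alpha|\lesssim|F|_{|\alpha|}.
\end{equation}

\begin{lemma}\label{lem-null}
Let $U$ be symmetric. Then
\begin{equation}\label{est-null}
|\N(W,W)|_j\lesssim\jp x^{-1}|a|_{j+1}|W|_{j+1},\qquad |q|_j\lesssim\jp x^{-1}|U|_{j+1}^2.
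\end{equation}
If $d=2$, then $v\cdot\nabla=0$. If $d=3$, then $v\cdot\nabla=\rho\,\Omega$ for a scalar function $\rho$ with
\begin{equation}\label{est-rho}
\|\rho\|_{j,p}\lesssim\|\nabla V\|_{j,p},\qquad p\in\{r',\infty\}.
\end{equation}
\end{lemma}
\begin{proof}
The last term of \eqref{eq-q} vanishes in both classes. For two vector fields write $X\wedge X'=XF\,X'G-X'F\,XG$. Expanding both sides, one checks that
\begin{align*}
x_1Q_1+x_2Q_2&=S\wedge\p_3,& x_3Q_1&=\p_1\wedge S-\p_2\wedge\Omega,\\
x_1Q_2-x_2Q_1&=\Omega\wedge\p_3,& x_3Q_2&=\p_2\wedge S+\p_1\wedge\Omega.
\end{align*}
Therefore
\begin{equation*}
\jp x\,|Q_i(F,G)|\lesssim\big(|\nabla F|+|SF|+|\Omega F|\big)\big(|\nabla G|+|SG|+|\Omega G|\big).
\end{equation*}
Moreover, $\Gamma^\alpha Q_i(F,G)$ is a linear combination of the $Q_i(F_\gamma,G_{\gamma'})$ with $|\gamma|+|\gamma'|\le|\alpha|$. With \eqref{eq-rot}, this proves \eqref{est-null}.

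The form of $\mathbf g$ shows that $v_1=v_3=0$ when $d=2$. When $d=3$, it shows that $v=(-\p_2\Psi,\p_1\Psi,0)$ with $\Psi$ axisymmetric. Thus $v=\rho\,e_3\times x$. Since $\p_1v_2-\p_2v_1=(2+x_1\p_1+x_2\p_2)\rho$, we have
\begin{equation*}
\rho(x)=\int_0^1(\p_1v_2-\p_2v_1)(\lambda x_1,\lambda x_2,x_3)\,\lambda\,d\lambda.
\end{equation*}
This average commutes with $S$ and $\p_3$, and horizontal derivatives only add powers of $\lambda$. Minkowski's inequality gives \eqref{est-rho}, because $\int_0^1\lambda^{1-2/p}d\lambda<\infty$ for $p>1$.
\end{proof}

\subsection{Bootstrap argument}
We treat three cases together, each with its own final time $T_*$:
\begin{itemize}
\item[(A)] \eqref{eq-nr} holds, $U_{in}$ is symmetric, and $T_*=\infty$;
\item[(B)] $\beta\neq f$, $U_{in}$ is symmetric, and $T_*=c\,\ep^{-2}|\ln\ep|^2$;
\item[(C)] \eqref{eq-nr} holds, $d=3$, and $T_*=\ep^{-s/600}$.
\end{itemize}
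The energy and the decay norms are
\begin{gather*}
E(t)^2=\sum_{|\alpha|\le s}\|U_\alpha(t)\|_{L^2}^2,\\
Z_j(t)=\jp t^{1/2}\|U\|_{j,*}+\jp t^\kappa\big(\|U\|_{j,r}+\||D|^{-1}W\|_{j+1,r}\big).
\end{gather*}

The standard mollified energy method \cite[Chapter 3]{MB02} gives a unique local solution in $C_tH^s$. It also propagates $E$, since the commutator of $S$ with a smooth frequency cutoff is another such cutoff. The solution continues as long as $E$ stays bounded, and it keeps \eqref{eq-pv} and any symmetry of the datum. By Duhamel's formula and Lemma \ref{lem-lin} below, $Z_j$ is finite and continuous for $j\le s-6$, and $Z_n(0)\lesssim\ep$.

\medskip
\noindent\textbf{Bootstrap hypothesis:} Let $\ep_1=C_0\ep$. Suppose that, for some finite $T\le T_*$, the solution exists on $[0,T]$ and
\begin{equation}\label{bh}
Z_n(t)\le\ep_1,\qquad 0\le t\le T.
\end{equation}
We choose first $C_0$ large, then $c$ small, and then $\ep_0$ small. Implicit constants do not depend on $C_0$.

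\begin{proposition}\label{prop-bs}
In each of the cases {\rm(A)--(C)}, \eqref{bh} implies $Z_n(t)\le\frac12\ep_1$ on $[0,T]$.
\end{proposition}

We prove this at the end of Section \ref{sec-dec}. Since \eqref{bh} also controls $E$ by Proposition \ref{prop-en}, a continuity argument then extends the solution and \eqref{bh} up to $T_*$.

\section{Energy estimates}
\begin{proposition}\label{prop-en}
Under \eqref{bh} we have, on $[0,T]$,
\begin{equation*}
E(t)\lesssim\ep\jp t^{C\ep_1^2}\ \text{ in {\rm(A)}},\qquad
E(t)\lesssim\ep\,e^{C\ep_1\sqrt t}\ \text{ in {\rm(B)}},\qquad
E(t)\lesssim\ep\ \text{ in {\rm(C)}}.
\end{equation*}
In all three cases $E(t)\lesssim\ep\jp t^{1/2}$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{The basic inequality}
The operators $\p_i$ and $S-1$ commute with $\PP$ and $\A$, and they obey the Leibniz rule on $\N$. Hence, for $|\alpha|\le s$,
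\begin{equation}\label{eq-ua}
\p_tU_\alpha+\PP(u\cdot\nabla U_\alpha)+\A U_\alpha=-\PP\mathcal F^\alpha,\qquad
\mathcal F^\alpha=\sum_{0\ne\gamma\le\alpha}\binom\alpha\gamma u_\gamma\cdot\nabla U_{\alpha-\gamma}.
\end{equation}
In each product both factors have order at most $s$. We call $u_\gamma$ the \emph{low factor} if $|\gamma|\le s/2$; otherwise the low factor is $\nabla U_{\alpha-\gamma}$. Its order is at most $s/2+1$, so \eqref{bh} gives
\begin{equation}\label{est-f}
\|\mathcal F^\alpha\|_{L^2}\lesssim\ep_1\jp t^{-1/2}E.
\end{equation}

Below we use the product rule for $D_t$ on functions $G$ with $G$ and $D_tG$ in $L^\infty_tL^2$. This is justified by Friedrichs' commutator lemma, since $u$ is Lipschitz. In particular,
\begin{equation}\label{eq-en}
\frac d{dt}E^2=-2\sum_{|\alpha|\le s}\int\mathcal F^\alpha\cdot U_\alpha\,dx.
\end{equation}
By \eqref{est-f} and Gronwall's inequality, $E\lesssim\ep\,e^{C\ep_1\sqrt t}$. In case (B) the exponential is at most $2$ for $t\le\ep^{-1}$. If $c$ is small, it is at most $\ep^{-1/2}\le t^{1/2}$ for $\ep^{-1}\le t\le T_*$. This settles case (B).

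From now on we assume \eqref{eq-nr}, and we put
\begin{equation*}
\mu(t)=\ep_1^2\jp t^{-1}\ \text{ in (A)},\qquad \mu(t)=\ep_1^2\jp t^{-1+\delta}\ \text{ in (C)}.
\end{equation*}

\subsection{Removal of the vortical part}
We claim that $U$ may be replaced by $W$ in all three factors of \eqref{eq-en}, with an error $O(\mu E^2)$.

We begin with the low factor. By \eqref{eq-v} and \eqref{eq-bern},
\begin{equation*}
\|\nabla V\|_{n-3,\infty}\lesssim\|\theta\curl u\|_{n-1,\infty}\lesssim\ep_1^2\jp t^{-1}.
\end{equation*}
This suffices whenever the low factor contains an ordinary derivative. The only other possibility is $v_\gamma\cdot\nabla U_{\alpha-\gamma}$ with $\Gamma^\gamma=(S-1)^j$ and $j\le s/2$. For 2D3C flows this term vanishes. For axisymmetric flows it equals $(S^j\rho)\,\Omega U_{\alpha-\gamma}$, whose $L^2$ norm is $O(\mu E)$ by \eqref{eq-rot} and \eqref{est-rho}. In case (C), take $p=r/\delta$ and interpolate between $L^r$ and $L^\infty$:
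\begin{equation*}
\|V\|_{n-3,\infty}\lesssim\|\theta\curl u\|_{n-1,p}\lesssim\|U\|_{n,r}^{\delta}\|U\|_{n,\infty}^{2-\delta}\lesssim\mu.
\end{equation*}

Once the low factor has been replaced, it is $O(\ep_1\jp t^{-1/2})$ in $L^\infty$. For the other two factors it is then enough to show that
\begin{equation}\label{est-vh}
\|V\|_{s,2}\lesssim\ep_1\jp t^{-1/2}E.
\end{equation}
By \eqref{eq-v}, $V_\alpha$ is a combination of terms $|D|^{-1}m(\curl u_\gamma\cdot\nabla\theta_{\gamma'})$ with $|\gamma|+|\gamma'|\le s$. We write the product as $\dv(\theta_{\gamma'}\curl u_\gamma)$ if $|\gamma|\le s/2$, and as $\dv(u_\gamma\times\nabla\theta_{\gamma'})$ otherwise. The divergence cancels $|D|^{-1}$, and the remaining derivative falls on the factor of lower order. This proves \eqref{est-vh} and the claim.

\subsection{Integration by parts in time}
It remains to treat finitely many integrals $I(t,0)$, where
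\begin{equation*}
I(t,\tau)=\int G_1G_2G_3\,dx,\qquad G_i=m_i^\tau U_{\alpha_i}.
\end{equation*}
Here $m_i^\tau$ is a row of $e^{\tau\A}\Pi$, $|\alpha_1|\le s/2+1$, and $|\alpha_2|,|\alpha_3|\le s$. We have
\begin{equation}\label{est-g}
\|G_1\|_{W^{1,\infty}}\lesssim\jp\tau^C\ep_1\jp t^{-1/2},\qquad \|G_2\|_{L^2}+\|G_3\|_{L^2}\lesssim E.
\end{equation}

Apply $m_i^\tau$ to \eqref{eq-ua}. Since $m_i^\tau\PP=m_i^\tau$ and $m_i^\tau\A=\p_\tau m_i^\tau$, we get
\begin{equation*}
R_i:=(D_t+\p_\tau)G_i=[u\cdot\nabla,m_i^\tau]U_{\alpha_i}-m_i^\tau\mathcal F^{\alpha_i}.
\end{equation*}
Lemma \ref{lem-com} and \eqref{est-f} show that no derivative is lost:
\begin{equation*}
\|R_2\|_{L^2}+\|R_3\|_{L^2}\lesssim\jp\tau^C\ep_1\jp t^{-1/2}E.
\end{equation*}
For the low factor we write instead $R_1=u\cdot\nabla G_1-m_1^\tau\Gamma^{\alpha_1}\dv(u\otimes U)$. Then \eqref{eq-bern} gives $\|R_1\|_{L^\infty}\lesssim\jp\tau^C\ep_1^2\jp t^{-1}$. Because $\dv u=0$,
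\begin{equation}\label{eq-i}
(\p_t+\p_\tau)I=\int\big(R_1G_2G_3+G_1R_2G_3+G_1G_2R_3\big)dx=O\big(\jp\tau^C\mu E^2\big).
\end{equation}

We have $\hat G_1\in L^1$ and $\hat G_2,\hat G_3\in L^2$. By \eqref{eq-group} and Plancherel's theorem, $I(t,\cdot)$ is therefore the Fourier transform of a finite measure supported in $\Sigma$. Combining \eqref{eq-h} and \eqref{eq-i},
\begin{equation*}
I(t,0)=-\frac d{dt}\int h(\tau)I(t,\tau)\,d\tau+O(\mu E^2).
\end{equation*}
By \eqref{est-g}, the integral under the time derivative is $O(\ep_1E^2)$. Moving these terms to the left of \eqref{eq-en}, we obtain a functional $\mathcal E=(1+O(\ep_1))E^2$ with $|\mathcal E'|\lesssim\mu\,\mathcal E$. Hence
\begin{equation*}
E(t)\lesssim\ep\exp\Big(C\int_0^t\mu\Big).
\end{equation*}
This is the stated bound in case (A). In case (C), $\int_0^{T_*}\mu\lesssim\ep_1^2\ep^{-1/6}\le1$. Proposition \ref{prop-en} is proved.

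\section{Dispersive estimates}\label{sec-dec}
We measure the wave part in the norm
\begin{equation*}
\|F\|_{X_j(t)}=\jp t^{1/2}\|F\|_{j,*}+\jp t^\kappa\||D|^{-1}F\|_{j+1,r}.
\end{equation*}
Since $\|W\|_{j,r}\lesssim\||D|^{-1}W\|_{j+1,r}$, it follows from \eqref{eq-bern} that
\begin{equation}\label{est-z}
Z_j(t)\lesssim\|W\|_{X_j(t)}+\jp t^{1/2}\|V\|_{j+2,r}.
\end{equation}
The goal of this section is to show that $U$ stays close to $W^{lin}=e^{-t\A}\Pi U_{in}$.

\begin{proposition}\label{prop-dec}
In each of the cases {\rm(A)--(C)}, \eqref{bh} implies that on $[0,T]$
\begin{equation}\label{est-dec}
\|W-W^{lin}\|_{X_n(t)}+\jp t^{1/2}\|V\|_{n+2,r}\le\ep^{11/10}.
\end{equation}
\end{proposition}

We need one linear estimate, whose proof is postponed to the appendix.

\begin{lemma}\label{lem-lin}
Let $\beta\neq f$, $m\in\M$ and $0\le t'\le t$. Then
\begin{equation*}
\|e^{-(t-t')\A}\Pi\,mF\|_{X_j(t)}\lesssim\frac{\jp t^{1/2}}{\jp{t-t'}^{1/2}}\,\|F\|_{j+4,1}.
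\end{equation*}
For $m=e^{-\tau\A}$ the constant is $O(\jp\tau^C)$.
\end{lemma}

In Duhamel's formula it is combined with
\begin{equation}\label{eq-int}
\int_0^t\frac{\jp t^{1/2}}{\jp{t-t'}^{1/2}}\jp{t'}^{-b}\,dt'\lesssim
\begin{cases}1,&b>1,\\ \jp t^{1-b},&0\le b<1.\end{cases}
\end{equation}

\subsection{Interpolation and quadratic terms}
\begin{lemma}\label{lem-int}
Under \eqref{bh}, $\Z(t):=Z_{n+10}(t)\lesssim\ep_1\jp t^\delta$.
\end{lemma}
\begin{proof}
Recall that $E\lesssim\ep\jp t^{1/2}$. We have $\|\N(U,U)\|_{s-2,1}\lesssim E^2$ and, by Sobolev embedding, $\|V\|_{s-4,r}\lesssim E$. So \eqref{eq-w}, Lemma \ref{lem-lin} and \eqref{est-z} give the rough bound $Z_{s-6}\lesssim\ep\jp t^3$.

Each $\Gamma\in\{\p_i,S-1\}$ generates a group that is bounded on $L^r$ and for $\|\cdot\|_{0,*}$, uniformly for parameters in $[0,1]$. In either norm, Taylor's formula gives
\begin{equation*}
\|\Gamma F\|\lesssim\lambda^{-1}\|F\|+\lambda\|\Gamma^2F\|,\qquad0<\lambda\le1.
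\end{equation*}
Taking $\lambda^2=Z_{j-1}/Z_{j+1}$, we get $Z_j^2\lesssim Z_{j-1}Z_{j+1}$. It follows that $Z_{n+10}\lesssim Z_n^{1-\vartheta}Z_{s-6}^\vartheta$ with $\vartheta=10/(s-6-n)$. Finally, $3\vartheta\le60/(s-32)\le\delta$.
\end{proof}

In all three cases, \eqref{eq-v} now gives
\begin{equation}\label{est-v}
\jp t^{1/2}\|V\|_{n+2,r}\lesssim\jp t^{1/2}\|U\|_{n+3,\infty}\|U\|_{n+3,r}\lesssim\jp t^{-\kappa}\Z^2\lesssim\ep_1^2.
\end{equation}

\begin{lemma}\label{lem-quad}
In cases {\rm(A)} and {\rm(B)}, for $j\le n+5$,
\begin{align}
\|\N(W,W)\|_{j,1}&\lesssim\jp t^{-2\kappa}\Z^2,\label{est-n1}\\
\|\mathcal R\|_{j,1}&\lesssim\jp t^{-\frac12-2\kappa}\Z^3,\label{est-r1}\\
\|LW\|_{j,r'}&\lesssim\jp t^{-\frac12-\kappa}\Z^2.\label{est-lw}
\end{align}
\end{lemma}
\begin{proof}
We have $\|a\|_{j+1,r}\lesssim\jp t^{-\kappa}\Z$. Apply H\"older's inequality to \eqref{est-null}, with the exponents \eqref{eq-exp}. Placing both functions in $L^r$ gives \eqref{est-n1}. Placing the second one in $L^\infty$ gives
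\begin{equation*}
\|\N(W,W)\|_{j,r'}+\|q\|_{j,r'}\lesssim\jp t^{-\frac12-\kappa}\Z^2.
\end{equation*}
By \eqref{eq-v} and \eqref{est-rho}, $\nabla V$ and $\rho$ satisfy the same bound; we set $\rho=0$ if $d=2$. By Lemma \ref{lem-null} and \eqref{eq-rot},
\begin{equation*}
|\mathcal R|_j\lesssim|W|_j|\nabla V|_j+|U|_j|\rho|_j.
\end{equation*}
Placing $W$ and $U$ in $L^r$ gives \eqref{est-r1}. Placing them in $L^\infty$ gives $\|\mathcal R\|_{j,r'}\lesssim\jp t^{-1-\kappa}\Z^3$. Since $\jp t^{-1/2}\Z\lesssim1$, \eqref{est-lw} follows from \eqref{eq-w}.
\end{proof}

\subsection{Improvement of the decay bound}
\begin{proof}[Proof of Proposition \ref{prop-dec}]
By \eqref{est-v}, only $W$ remains to be estimated.

In case (B), Lemmas \ref{lem-int} and \ref{lem-quad} give
\begin{equation*}
\|\N(U,U)\|_{n+4,1}\lesssim\ep_1^2\jp t^{-\frac23+4\delta}\le\ep_1^2\jp t^{-3/5}.
\end{equation*}
By Lemma \ref{lem-lin} and \eqref{eq-int},
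\begin{equation*}
\|W-W^{lin}\|_{X_n(t)}\lesssim\ep_1^2\jp t^{2/5}\lesssim C_0^2\,\ep^{6/5}|\ln\ep|^{4/5}.
\end{equation*}
This implies \eqref{est-dec} for small $\ep$.

In cases (A) and (C) we first remove the quadratic term. Define
\begin{equation*}
\N_\tau(F,G)=e^{-\tau\A}\Pi\,\N(e^{\tau\A}\Pi F,\,e^{\tau\A}\Pi G),\qquad B=\int h(\tau)\N_\tau\,d\tau.
\end{equation*}
Differentiating this definition gives
\begin{equation*}
L\N_\tau(W,W)=\N_\tau(LW,W)+\N_\tau(W,LW)-\p_\tau\N_\tau(W,W).
\end{equation*}
By \eqref{eq-group}, the identity \eqref{eq-h} applies to the spatial Fourier transform of $\N_\tau(W,W)$ at each frequency. Thus $\int h\,\p_\tau\N_\tau(W,W)\,d\tau=\Pi\N(W,W)$, and \eqref{eq-w} becomes
\begin{equation}\label{eq-nf}
L\big(W-B(W,W)\big)=-\Pi\mathcal R-\int h(\tau)\,e^{-\tau\A}\Pi\,\mathcal C_\tau\,d\tau,
\end{equation}
where
\begin{equation*}
\mathcal C_\tau=\N(e^{\tau\A}LW,e^{\tau\A}W)+\N(e^{\tau\A}W,e^{\tau\A}LW).
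\end{equation*}

We first bound the boundary terms. On divergence-free fields $\N$ is a divergence. Hence \eqref{eq-bern} and the multiplier bounds give
\begin{equation*}
\|B(W,W)\|_{n,*}\lesssim\jp t^{-1}\Z^2,\qquad \||D|^{-1}B(W,W)\|_{n+1,r}\lesssim\jp t^{-\frac12-\kappa}\Z^2.
\end{equation*}
So $\|B(W,W)\|_{X_n(t)}\lesssim\ep_1^2$. At time zero, $\|\N(e^{\tau\A}W,e^{\tau\A}W)\|_{n+4,1}\lesssim\ep^2$. By Lemma \ref{lem-lin}, the free evolution of $B(W,W)(0)$ is then $O(\ep^2)$ in $X_n(t)$.

We turn to the cubic terms. In case (A), we use
\begin{equation*}
\|\mathcal C_\tau\|_{n+4,1}\lesssim\jp\tau^C\|LW\|_{n+5,r'}\|W\|_{n+5,r}
\end{equation*}
together with Lemmas \ref{lem-int} and \ref{lem-quad}. This gives
\begin{equation}\label{est-cub}
\|\mathcal R\|_{n+4,1}+\jp\tau^{-C}\|\mathcal C_\tau\|_{n+4,1}\lesssim\ep_1^3\jp t^{-\frac76+5\delta}\le\ep_1^3\jp t^{-11/10}.
\end{equation}
By Lemma \ref{lem-lin} and \eqref{eq-int}, the Duhamel integral in \eqref{eq-nf} is $O(\ep_1^3)$ in $X_n(t)$.

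In case (C), \eqref{eq-w} and \eqref{eq-v} give
\begin{equation*}
\|LW\|_{n+5,3/2}+\|V\|_{n+5,3/2}\lesssim\|U\|_{n+6,3}^2.
\end{equation*}
Also $\|U\|_{n+6,3}\lesssim\jp t^{-\kappa}\Z$, since $r<3$. By H\"older's inequality, the left side of \eqref{est-cub} is now $O(\ep_1^3\jp t^{-1+6\delta})$. The Duhamel integral is therefore $O(\ep_1^3\jp t^{6\delta})$, which is $O(C_0^3\ep^2)$ for $t\le T_*$.

In both cases \eqref{est-dec} follows for small $\ep$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-bs} and of Theorems \ref{thm-global}, \ref{thm-res}{\rm(i)} and \ref{thm-3d}]
Lemma \ref{lem-lin} gives $\|W^{lin}\|_{X_n(t)}\lesssim\ep$. With \eqref{est-z} and \eqref{est-dec}, we get $Z_n\lesssim\ep$. This is at most $\frac12\ep_1$ if $C_0$ is large, which proves Proposition \ref{prop-bs}. The solution thus exists up to $T_*$ and satisfies \eqref{main-d}. The $H^s$ bounds are those of Proposition \ref{prop-en}.

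It remains to prove \eqref{main-s}. By \eqref{est-cub} and the embedding $W^{4,1}\subset L^2$, the right side of \eqref{eq-nf} is $O(\ep^3\jp t^{-11/10})$ in $H^n$. The group $e^{t\A}$ is unitary on $H^n$. So $e^{t\A}(W-B(W,W))$ converges in $H^n$ to a limit $W_\infty=O(\ep)$, with error $O(\ep^3\jp t^{-1/10})$. Moreover,
\begin{equation*}
\|B(W,W)\|_{H^n}+\|V\|_{H^n}\lesssim\jp t^{-1/2}\Z E\lesssim\ep^2\jp t^{-1/4}.
\end{equation*}
Hence \eqref{main-s} holds with $U_\infty=e^{-t\A}W_\infty$.
\end{proof}

\section{Growth in the resonant range}
This section proves Theorem \ref{thm-res}(ii). For 2D3C flows, put
\begin{equation*}
\mathbf u=(u_1,u_3),\qquad\mathbf b=(u_2,\theta),\qquad\Lambda=\operatorname{diag}(f,\beta),\qquad\nabla^\perp=(-\p_3,\p_1).
\end{equation*}
Then \eqref{eq-main} becomes
\begin{equation}\label{eq-2d}
D_t\mathbf u+\nabla p=\Lambda\mathbf b,\qquad D_t\mathbf b+\Lambda\mathbf u=0,\qquad\dv\mathbf u=0.
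\end{equation}
Every divergence-free datum with $\mathbf b=0$ is admissible. Exchanging the two coordinates exchanges $f$ and $\beta$, so we may assume $\beta>2f$. Fix $K\ge1$ and let $T=K^2\ep^{-2}$. For small $\ep$, the results of case (B) apply on $[0,T]$.

\subsection{The background wave}\label{sec-back}
Choose $\psi$ such that $\hat\psi\in C_c^\infty(\{\xi_1\ne0\})$ is even and nonnegative, $\hat\psi(1,0)>0$, and $\|\nabla^\perp\psi\|_{\mathcal D}\le\frac12$. Let $\bar U=(\bar{\mathbf u},\bar{\mathbf b})$ be the smooth solution with datum $(\ep\nabla^\perp\psi,0)$. It is odd in $x$, so its flow fixes the origin. A dot will denote $\p_t+\bar{\mathbf u}\cdot\nabla$.

By \eqref{eq-2d}, the map $Y=x+\Lambda^{-1}\bar{\mathbf b}$ satisfies $\dot Y=0$ and $Y|_{t=0}=x$. It is thus the inverse of the flow map, and $\det\nabla Y=1$. By \eqref{main-d}, $\nabla Y=I+O(\ep)$.

The linear solution has $\Lambda^{-1}\mathbf b=-\ep\,\omega^{-1}\sin(t\omega)\nabla^\perp\psi$. Hence \eqref{est-dec} gives
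\begin{equation*}
\nabla Y(t,0)=I+\frac\ep{4\pi^2}\int\frac{\sin t\omega}{\omega}\,\xi^\perp\otimes\xi\;\hat\psi\,d\xi+O\big(\ep^{11/10}\jp t^{-1/2}\big).
\end{equation*}
On the support of $\hat\psi$, the only critical points of $\omega$ as a function of the angle are the nondegenerate maxima at $\xi_3=0$, where $\omega=\beta$. Stationary phase in the angle yields, for some $c_1>0$,
\begin{equation}\label{eq-y}
\nabla Y(t,0)=I+\frac{c_1\ep}{\jp t^{1/2}}\sin\Big(\beta t-\frac\pi4\Big)\begin{pmatrix}0&0\\1&0\end{pmatrix}+O(\varrho(t)).
\end{equation}
Here $\varrho=\ep\jp t^{-3/2}+\ep^{11/10}\jp t^{-1/2}$. Note that $\int_0^T\varrho\,dt\to0$ as $\ep\to0$.

\subsection{The amplitude equation}
Let $\omega_0=\beta/2$. Since $f<\omega_0<\beta$, there is a unit vector $\ell_0$ with positive entries such that $|\Lambda\ell_0|=\omega_0$. Write $\ell_0=\xi_0^\perp$ and define
\begin{equation*}
\Phi=\xi_0\cdot Y,\qquad \ell=\nabla^\perp\Phi=(\nabla Y)^{-1}\ell_0.
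\end{equation*}
These satisfy
\begin{equation}\label{eq-l}
\dot\Phi=0,\qquad\dot\ell=\ell\cdot\nabla\bar{\mathbf u},\qquad\ell\cdot\nabla Y=\ell_0,\qquad\tfrac12\le|\ell|\le2.
\end{equation}
Let $y(t,x)$ solve, along each trajectory,
\begin{equation}\label{eq-hill}
\big(|\ell|^2\dot y\big)^{\displaystyle\cdot}+(\Lambda\ell\cdot\Lambda\ell_0)\,y=0,\qquad y|_{t=0}=0,\quad\dot y|_{t=0}=1.
\end{equation}

\begin{lemma}\label{lem-hill}
If $\ep$ is small enough depending on $K$, then $|y(T,0)|+|\dot y(T,0)|\gtrsim e^{cK}$.
\end{lemma}
\begin{proof}
We work at $x=0$. By \eqref{eq-y} and $\beta^2=4\omega_0^2$,
\begin{equation*}
|\ell|^2=1-2\eta+O(\varrho),\qquad\Lambda\ell\cdot\Lambda\ell_0=\omega_0^2(1-4\eta)+O(\varrho),
\end{equation*}
where $\eta=c_2\ep\jp t^{-1/2}\sin(\beta t-\frac\pi4)$. The constant $c_2>0$ is $c_1$ times the product of the entries of $\ell_0$. Set $\zeta=e^{i\omega_0t}(\omega_0y+i|\ell|^2\dot y)$. Then \eqref{eq-hill} becomes
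\begin{equation*}
\dot\zeta=i\omega_0\eta\big(\zeta+3e^{i\beta t}\bar\zeta\big)+O(\varrho|\zeta|),\qquad\zeta(0)=i.
\end{equation*}

Pass to the slow time $\tau=\ep^2t\in[0,K^2]$. The coefficients are then bounded by $C\tau^{-1/2}$ plus a term that tends to zero in $L^1$. So, along any sequence $\ep\to0$, the functions $\zeta$ are bounded and equicontinuous in $\tau$.

The function $\sin(\beta t-\frac\pi4)$ has mean zero, while $e^{i\beta t}\sin(\beta t-\frac\pi4)$ has mean $\frac i2e^{i\pi/4}$. By the Riemann--Lebesgue lemma, every uniform limit $\zeta_0$ solves
\begin{equation*}
\frac{d\zeta_0}{d\tau}=-c_3e^{i\pi/4}\tau^{-1/2}\,\bar\zeta_0,\qquad\zeta_0(0)=i,\qquad c_3=\tfrac32\omega_0c_2.
\end{equation*}
This problem has a unique solution, so $\zeta\to\zeta_0$ uniformly. The solution satisfies
\begin{equation*}
\operatorname{Im}\big(e^{-i\pi/8}\zeta_0(\tau)\big)=\cos(\pi/8)\,e^{2c_3\sqrt\tau}.
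\end{equation*}
Taking $\tau=K^2$ proves the lemma.
\end{proof}

\subsection{Short waves}
Fix $\ep$ as in Lemma \ref{lem-hill}. Choose $A_0\in C_c^\infty(\{|x|<1\})$ with $\|A_0\|_{L^2}=1$, and put $z=A_0(Y)\,y$. Then $z$ also solves the differential equation in \eqref{eq-hill}. Since $Y$ preserves area, Lemma \ref{lem-hill} gives
\begin{equation}\label{est-amp}
\|z(T)\|_{L^2}+\|\dot z(T)\|_{L^2}\gtrsim e^{cK},
\end{equation}
provided that $A_0$ is supported close enough to the origin. For $\lambda\gg1$, define $U'=(\mathbf u',\mathbf b')$ by
\begin{equation*}
\mathbf u'=\lambda^{-1}\nabla^\perp(\dot z\sin\lambda\Phi),\qquad\mathbf b'=-z\,\Lambda\ell_0\cos\lambda\Phi.
\end{equation*}

In this subsection, $O(\cdot)$ and $o(\cdot)$ refer to $L^2$ norms as $\lambda\to\infty$, uniformly on $[0,T]$, with everything else fixed. By \eqref{eq-l},
\begin{align*}
\dot{\mathbf b}'+\mathbf u'\cdot\nabla\bar{\mathbf b}+\Lambda\mathbf u'&=\dot z\,\Lambda(\ell\cdot\nabla Y-\ell_0)\cos\lambda\Phi+O(\lambda^{-1})=O(\lambda^{-1}),\\
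\dot{\mathbf u}'+\mathbf u'\cdot\nabla\bar{\mathbf u}-\Lambda\mathbf b'&=\big(\ddot z\,\ell+2\dot z\,\dot\ell+z\Lambda^2\ell_0\big)\cos\lambda\Phi+O(\lambda^{-1}).
\end{align*}
By \eqref{eq-hill}, the last bracket is orthogonal to $\ell$. It therefore equals $g\nabla\Phi$ for a smooth, compactly supported $g$, and
\begin{equation*}
g\nabla\Phi\cos\lambda\Phi=\nabla(\lambda^{-1}g\sin\lambda\Phi)+O(\lambda^{-1}).
\end{equation*}

Let $U^{app}=\bar U+c_*\ep\lambda^{-s}U'$. The self-interaction of the added wave is $O(\lambda^{1-2s})$. So $U^{app}$ solves \eqref{eq-2d}, for a suitable pressure, up to an error $O(\lambda^{-s-1})$. Its Lipschitz norm is bounded in $\lambda$.

The datum $U^{app}(0)$ has $\mathbf b=0$, so it is admissible. If $c_*>0$ is small, depending only on $s$, then $\|U^{app}(0)\|_{\mathcal D}\le\ep$ for large $\lambda$. Let $U^\lambda$ be the exact solution with this datum. It exists on $[0,T]$ by Theorem \ref{thm-res}(i). The $L^2$ energy estimate for $U^\lambda-U^{app}$ gives
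\begin{equation*}
U^\lambda(T)-\bar U(T)=c_*\ep\lambda^{-s}\big(U'(T)+o(1)\big).
\end{equation*}

Since $|\nabla\Phi|\ge\frac12$, nonstationary phase shows that the part of $U'(T)$ with frequencies $|\xi|\le\lambda/4$ is $o(1)$. It also shows that
\begin{equation*}
\lim_{\lambda\to\infty}\|U'(T)\|_{L^2}^2=\frac12\int\big(\dot z^2|\ell|^2+\omega_0^2z^2\big)(T)\,dx.
\end{equation*}
With \eqref{est-amp}, we conclude that $\|U^\lambda(T)-\bar U(T)\|_{H^s}\gtrsim\ep\,e^{cK}$ for large $\lambda$. The constant does not depend on $K$, $\ep$ or $A_0$. One of the two solutions $U^\lambda$, $\bar U$ thus satisfies the bound of Theorem \ref{thm-res}(ii). Finally, $\jp T^{C\ep^2}\to1$ as $\ep\to0$, so \eqref{main-e} fails once $K$ is large.

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{lem-lin}]
We integrate in polar coordinates, as in \cite{EW15,DMX26}, and keep track of the faster decay away from the degenerate directions, as in \cite{JW24,LSWZ25}.

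Let $\tilde\varphi\in C_c^\infty(0,\infty)$ equal $1$ on $[\frac12,2]$, and set
\begin{equation*}
\mathcal K(t,x)=\int_{\R^d}e^{ix\cdot\xi+it\omega(\xi)}\tilde\varphi(|\xi|)\,d\xi=\int_{\mathbb S^{d-1}}e^{it\omega(\nu)}G(x\cdot\nu)\,d\nu.
\end{equation*}
Here $G(y)=\int_0^\infty e^{i\lambda y}\tilde\varphi(\lambda)\lambda^{d-1}d\lambda$ is a Schwartz function. We claim that
\begin{equation}\label{est-k}
\|\mathcal K(t)\|_{L^\infty}\lesssim\jp t^{-1/2},\qquad\|\mathcal K(t)\|_{L^r}\lesssim\jp t^{-\kappa},\qquad t\in\R.
\end{equation}

Write $\nu_3=\sin\phi$. If $d=2$, let $\phi$ run over the circle and put $\sigma=\sin\phi\cos\phi$. If $d=3$, let $\phi$ be the latitude and put $\sigma=\sin\phi$. By \eqref{def-om}, $\omega\,\p_\phi\omega=(f^2-\beta^2)\sin\phi\cos\phi$. So, on the circle or on each meridian, the angular measure is
\begin{equation*}
(\cos\phi)^{d-2}\,d\phi=\frac{\omega\,\p_\phi\omega}{(f^2-\beta^2)\,\sigma}\,d\phi.
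\end{equation*}

Split $\mathcal K=\sum_{l\le0}\mathcal K_l$ by inserting the cutoffs $\varphi(2^{-l}\sigma)$. The set $\{|\sigma|\le2^{l+1}\}$ has measure $O(2^l)$. Hence
\begin{equation*}
\|\mathcal K_l\|_{L^\infty}\lesssim2^l,\qquad\|\mathcal K_l\|_{L^2}\lesssim2^{l/2}.
\end{equation*}
As functions of $\phi$, both $x\cdot\nu$ and $\sigma$ have a bounded number of intervals of monotonicity. Therefore $G(x\cdot\nu)\,\omega\,\varphi(2^{-l}\sigma)/\sigma$ has supremum and total variation $O(2^{-l})$, uniformly in $x$. Since $\p_\phi\omega\,e^{it\omega}=(it)^{-1}\p_\phi e^{it\omega}$, one integration by parts gives
\begin{equation*}
\|\mathcal K_l\|_{L^\infty}\lesssim\min\big\{2^l,\,2^{-l}\jp t^{-1}\big\}.
\end{equation*}
Summing over $l$ gives the first bound in \eqref{est-k}. For the second,
\begin{equation*}
\|\mathcal K_l\|_{L^r}\le\|\mathcal K_l\|_{L^2}^{1-\kappa}\|\mathcal K_l\|_{L^\infty}^\kappa\lesssim2^{l(1-3\kappa)/2}\jp t^{-\kappa},
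\end{equation*}
and this is summable because $\kappa<\frac13$.

The symbol $\omega$ is homogeneous of degree zero. By \eqref{eq-group}, \eqref{est-k}, scaling and Young's inequality,
\begin{align*}
\|P_ke^{-t\A}\Pi\,mF\|_{L^\infty}&\lesssim\jp t^{-1/2}\,2^{dk}\|P_kF\|_{L^1},\\
\||D|^{-1}P_ke^{-t\A}\Pi\,mF\|_{L^r}&\lesssim\jp t^{-\kappa}\,2^{(d/r'-1)k}\|P_kF\|_{L^1}.
\end{align*}
For $d=2,3$ we have $0<d/r'-1<1$. So the two sums over $k$ are controlled by $\|F\|_{W^{4,1}}$ and $\|F\|_{W^{1,1}}$, respectively.

We apply these bounds to $\Gamma^\alpha F$, with $t-t'$ in place of $t$, and use $S|D|^{-1}=|D|^{-1}(S+1)$. Since $\kappa<\frac12$ and $\jp{t-t'}\le\jp t$, the lemma follows.
\end{proof}

\end{document}
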